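# The cohomology of BE₈ at the prime 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the groups $H^n(BE_8;\mathbb Z_{(3)})$ and $H^n(BE_8;\mathbb F_3)$ for all $n$. We prove that restriction to the maximal torus is onto the Weyl invariants, and that Adams' detection conjecture fails for $E_8$. The starting point is a closed equivariant form of Nakagawa's presentation of $H^*(E_8/T;\mathbb Z)$.

## 1. Introduction

Let $G=E_8$, with maximal torus $T$ and Weyl group $W$. Nakagawa [N] and Duan–Zhao [DZ] computed $H^*(G/T;\mathbb Z)$. Shepherd-Barron [SB] later described this ring through deformations of the $E_8$ singularity. The base of Borel's fibration $G/T\to BT\to BG$ has been much harder. To my knowledge, the best previous results are these.

* For simply connected simple groups at odd primes, the mod $p$ cohomology of the classifying space is known additively except for $(E_8,3)$; see [K]. In that case Mimura and Sambe [MS] computed the $E_2$-term of the Rothenberg–Steenrod spectral sequence, and Kameko and Mimura [KM1] proved that it does not collapse. Kameko [K] proved that the adjoint Chern class $c_{162}$ is nonzero mod 3.
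* For the same groups and primes, restriction to the torus is onto the mod $p$ Weyl invariants, with $(E_8,3)$ left open [KM2].
* Adams conjectured that, for compact connected groups and odd $p$, elementary abelian subgroups detect the mod $p$ cohomology of the classifying space. This holds for $(F_4,3)$ [B]. Fan [F] disproved it for $PU(p^2)$. I know of no earlier simply connected counterexample.

We settle all three questions for $(E_8,3)$.

**Theorem A.** We have $H^n(BE_8;\mathbb Z_{(3)})\cong\mathbb Z_{(3)}^{r_n}\oplus(\mathbb Z/3)^{\tau_n}$, where
$$r(q)=\sum r_nq^n=\prod_{d\in\{2,8,12,14,18,20,24,30\}}(1-q^{2d})^{-1},$$
and $\tau(q)=\sum\tau_nq^n$ is given by
$$\begin{aligned}(1-q^4)\tau(q)={}&\frac{n_1}{(1-q^{26})(1-q^{36})(1-q^{48})(1-q^{144})(1-q^{324})}\\&-\frac{q^{36}n_2}{(1-q^{36})(1-q^{62})(1-q^{108})(1-q^{120})(1-q^{432})}+\frac{n_3}{(1-q^{324})(1-q^{432})},\end{aligned}$$
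with
$$\begin{aligned}
n_1={}&(q^9+q^{21}+q^{26}+q^{30})(1-q^{248})+(1+q^4+q^9+q^{21})(q^{57}+q^{165})(1-q^{52}),\\
n_2={}&(q^9+q^{57}+q^{62}+q^{66})(1-q^{248})+(1+q^4+q^9+q^{57})(q^{21}+q^{165})(1-q^{124}),\\
n_3={}&q^{253}+q^{261}+q^{262}+(q^{21}+q^{57}+q^{165})\\&\quad\cdot(q^{92}+q^{200}+q^{236}+q^{248}+q^{252}+q^{253}+q^{256}+q^{257}+q^{261}+q^{262}).
\end{aligned}$$
In particular, $H^*(BE_8;\mathbb F_3)$ has Poincaré series $r(q)+(1+q^{-1})\tau(q)$.

**Theorem B.**

1. Restriction $H^*(BE_8)\to H^*(BT)^W$ is surjective with coefficients in $\mathbb Z_{(3)}$ and in $\mathbb F_3$.
2. Some nonzero class in $H^{113}(BE_8;\mathbb F_3)$ restricts to zero on every elementary abelian 3-subgroup.

Both theorems rest on a model defined over $\mathbb Z$. Put $S=H^*(BT;\mathbb Z)$ and $\mathfrak t=\operatorname{Spec}S$, with $H^2$ in *weight* 1. Give $x,y,z$ the weights $6,10,15$. Let $A$ be the affine space of polynomials
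$$F=F_0+\sum_m a_{30-\operatorname{wt}m}\,m,\qquad F_0=y^3+x^5-z^2,$$
where $m$ runs over the fifteen monomials of weight below 30. It is acted on by the group $U$ of substitutions
$$x\mapsto x+\gamma_6,\quad y\mapsto y+\gamma_4x+\gamma_{10},\quad z\mapsto z+\gamma_3x^2+\gamma_5y+\gamma_9x+\gamma_{15}.$$
The subscripts of the $a_i$ and $\gamma_i$ are their weights.

**Theorem C.** There is a graded morphism $\mathfrak t\to A$, $\lambda\mapsto F_\lambda$, such that
$$H_T^*(G/T;\mathbb Z)=\mathcal O\{(\lambda,\lambda',g)\in\mathfrak t\times\mathfrak t\times U: F_{\lambda'}=gF_\lambda\}.$$
For $\Bbbk=\mathbb Z,\mathbb Z_{(p)}$ or $\mathbb F_p$ there is a multiplicative spectral sequence
$$E_2^{s,2t}=H^s(U,\Bbbk[A])_{\text{weight }t}\Longrightarrow H^{s+2t}(BG;\Bbbk).\tag{1}$$
Its edge map is restriction to $E_2^{0,*}=H^*(BT;\Bbbk)^W$.

Setting $\lambda'=0$ presents $H^*(G/T;\mathbb Z)$ by the single equation $gF_\lambda=F_0$. The seven extra generators and fifteen relations have exactly the degrees found in [N].

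The del Pezzo construction of $F_\lambda$ is classical; compare [GS] and [SB]. The use of (1) is modelled on the Weierstrass Hopf algebroid for topological modular forms. We compute its $E_2$-term at 3 by a May-type degeneration and then prove that it collapses. We do not give a full ring presentation of $H^*(BE_8;\mathbb F_3)$, and the prime 2 remains open.

## 2. The integral model

A graded morphism of positively weighted affine spaces over $\mathbb Z$ is finite if, over every algebraically closed field, only the origin maps to the origin. Comparing coefficients shows that $gF_0=F_0$ over a field forces $g=1$. Hence
$$U\times A\to A\times A,\quad(g,F)\mapsto(F,gF),\quad\text{is finite.}\tag{2}$$
Over $\mathbb Q$, a unique substitution removes the terms linear in $z$ and the terms $xy^2,y^2,x^4$. So the action is free there, and the quotient is an affine space with weights $2,8,12,14,18,20,24,30$.

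**Lemma 1.** There is a graded morphism $\lambda\mapsto F_\lambda$ such that:

* (a) the map $U\times\mathfrak t\to A$, $(g,\lambda)\mapsto gF_\lambda$, is finite and faithfully flat;
* (b) for each $w\in W$ there is $g_w\in U(S)$ with $F_{w\lambda}=g_wF_\lambda$.

*Proof.* Write $S=\mathbb Z[t_1,\dots,t_8,t_0]/(t_1+\dots+t_8-3t_0)$, as in [N]. Let $D\subset\mathbb P(1,2,3)$ be the cuspidal curve $z^2=y^3$. Its smooth locus is $\mathbb G_a$, with coordinate $xy/z$.

Over $\mathfrak t$, embed $D$ in the plane by $2[0]+[t_0]$. Successively blow up the sections $t_1,\dots,t_8$ on its strict transforms. This gives a smooth $\mathbb G_m$-equivariant family $X\to\mathfrak t$ with $D\in|-K_X|$ and $\mathcal O(D)|_D\cong\mathcal O([0])$. On a geometric fibre, $K_X^\perp$ is the $E_8$ lattice, and the restriction $K_X^\perp\to\operatorname{Pic}^0D$ is $\lambda$.

The divisor $D$ is irreducible with $D^2=1$, so the fibres are weak del Pezzo surfaces. We use two classical facts [D]:

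* A weak del Pezzo surface is the minimal resolution of its anticanonical model, and exactly the $(-2)$-curves are contracted.
* If there are no $(-2)$-curves, every $W$-translate of an exceptional basis defines a blow-down to the plane.

Induction using $0\to\mathcal O((n-1)D)\to\mathcal O(nD)\to\mathcal O_D(n[0])\to0$ gives $H^1(X,\mathcal O(nD))=0$ for $n\ge0$. So the anticanonical ring is
$$S[u,x,y,z]/(y^3-z^2+u\Phi).$$
Here $u$ defines $D$, and $x,y,z$ are $\mathbb G_m$-homogeneous lifts of degrees $1,2,3$. Each anticanonical model is smooth at the cusp of $D$, so the coefficient of $ux^5$ is a unit. Normalize it to 1. If $u$ has weight 0, this forces the weights $6,10,15$ for $x,y,z$. Setting $u=1$ defines $F_\lambda$.

Suppose $gF_\lambda=F_0$ over an algebraically closed field. Then the anticanonical model has a rational double point of type $E_8$. Its exceptional curves span $K_X^\perp$ and miss $D$, so $\lambda=0$. Thus $U\times\mathfrak t\to A$ is finite. Both sides are regular of the same dimension, so (a) follows.

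For general $\lambda$ in characteristic zero, the second fact gives an isomorphism $X_\lambda\cong X_{w\lambda}$ that is the identity on $D$. After rescaling, the induced isomorphism of anticanonical rings is the identity modulo $u$. It fixes $u$ by our normalization, so it lies in $U$. Thus $F_\lambda$ and $F_{w\lambda}$ have the same rational normal form, and $g_w$ exists over $S\otimes\mathbb Q$. Its coordinates are integral over $S$ by (2), so they lie in $S$. ∎

**Proof of Theorem C.** Let $\Gamma$ be the coordinate ring in the statement. It is graded free over $S$ by (a). The coefficients of the rational normal form of $F_\lambda$ are algebraically independent $W$-invariants of the fundamental degrees. Hence $\Gamma_{\mathbb Q}=S_{\mathbb Q}\otimes_{S_{\mathbb Q}^W}S_{\mathbb Q}=H_T^*(G/T;\mathbb Q)$.

The sections $(\lambda,w\lambda,g_w)$ embed $\Gamma$ in $\prod_WS$. By the integral GKM theorem [HHH], $H_T^*(G/T;\mathbb Z)$ consists of the tuples with $f_w\equiv f_{ws_\alpha}\pmod\alpha$ for all roots $\alpha$. The sections for $w$ and $ws_\alpha$ agree on $\alpha=0$, because $U$ acts freely over $\mathbb Q$ and $S/\alpha$ is torsion-free. So $\Gamma\subset H_T^*(G/T;\mathbb Z)$, with finite index in each weight.

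To prove equality, we show that $\Gamma/p\to\prod_WS/p$ is injective for every $p$. Since $\Gamma$ is free of rank $|W|$, it suffices that the $|W|$ sections be generically distinct mod $p$. For odd $p$, the group $W$ acts faithfully on $\mathfrak t_{\mathbb F_p}$. For $p=2$ the kernel is $\{\pm1\}$. By homogeneity, $g_{-1}$ is $z\mapsto z+h$, where $h(x,y)$ is the coefficient of $z$ in $F_\lambda$. The condition $h=0$ is $U$-stable mod 2, so $h\ne0$ generically by (a). This proves the first assertion.

The simplicial space $X_s=((G/T)^{s+1})_{hG}$ realizes to $BG$, and $H^*(X_s;\mathbb Z)=\Gamma^{\otimes_Ss}$. This cosimplicial ring is that of the Čech nerve of $\mathfrak t\to[A/U]$: both are torsion-free, and their structure maps agree rationally. By faithfully flat descent, the skeletal spectral sequence has the $E_2$-term (1). The description of $E_2^{0,*}$ follows from the injectivity just proved. ∎

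## 3. A degeneration at 3

From now on we work over $\mathbb Z_{(3)}$ and put $k=\mathbb F_3$. Complete the square in $z$, and remove $x^4$ by translating $x$. This identifies $[A/U]$ with $[\operatorname{Spec}R/N]$, where $R$ is the polynomial ring on the coefficients of
$$F=y^3+x^5+a_2x^3y+a_4xy^2+a_8x^2y+a_{10}y^2+a_{12}x^3+a_{14}xy+a_{18}x^2+a_{20}y+a_{24}x+a_{30}.$$
The group $N=\mathbb G_a^2$ has coordinates $\gamma,\delta$ of weights $4,10$, and acts by
$$x\mapsto x+\kappa\gamma,\qquad y\mapsto y+\gamma x+\delta+\kappa\gamma^2/2,\qquad\kappa=-a_2/5.$$
The map $N\times\mathfrak t\to\operatorname{Spec}R$ is again finite and faithfully flat.

Write $H(P)=H^*(N,P)$ and $H=H(R)$. Superscripts $s,t$ denote cohomological degree and weight. Let $\beta$ be the integral Bockstein, and put
$$b_1=\beta[\gamma^3]\in H^{2,12},\qquad b_2=\beta[\delta^3]\in H^{2,30}.$$

### The Rees ring

Assign the following *orders*.

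| $3$ | $\gamma$ | $\delta$ | $a_2$ | $a_4$ | $a_8$ | $a_{10}$ | $a_{12}$ | $a_{14}$ | $a_{18}$ | $a_{20}$ | $a_{24}$ | $a_{30}$ |
|---|---|---|---|---|---|---|---|---|---|---|---|---|
| 1 | 1 | 3 | 2 | 2 | 3 | 4 | 3 | 5 | 6 | 7 | 8 | 9 |

Give $x,y$ orders $2,3$. Then $y^3+a_{12}x^3+a_{30}$ has order 9, the term $a_2x^3y$ has order 11, and all other terms of $F$ have order 10. So the action preserves the filtration by order, and its terms involving $a_2$ raise the order.

Rescale each variable, including $\gamma$ and $\delta$, by the corresponding power of a parameter $\sigma$. This gives an action of $N$ on
$$\widetilde R=\mathbb Z_{(3)}[\sigma,v,a_i]/(\sigma v-3).$$
This ring is graded by weight and order, with $\sigma,v$ of weight 0 and orders $-1,1$. Setting $\sigma=1$ recovers $R$. Put
$$\widetilde H=H(\widetilde R),\qquad E=H(\widetilde R/\sigma).$$
In each degree and weight, the cochains of $\widetilde R$ are finitely generated over the graded local ring $\mathbb Z_{(3)}[\sigma,v]/(\sigma v-3)$. So Nakayama's lemma applies to $\sigma$.

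Expanding the substitution gives
$$\widetilde R/\sigma=k[a_2]\otimes k[a_{12},a_{30}]\otimes\operatorname{Sym}M.$$
Here $a_{12},a_{30}$ are translated by $\gamma^3,\delta^3$. The module $M$ has the following basis, which transforms like the indicated polynomials under $(X,Y)\mapsto(X+\gamma,Y+\delta)$:
$$(v,a_4,a_8;\ a_{10},a_{14},a_{18};\ a_{20},a_{24})=(1,X,X^2;\ Y,2XY,X^2Y;\ Y^2,XY^2).$$
Let $K=\alpha_3^2$ be the Frobenius kernel of $N_k$. Shapiro's lemma gives
$$E=H^*(K,\operatorname{Sym}M)[a_2],\qquad H^*(K,k)=k[b_1,b_2]\otimes\Lambda(h_4,h_{10}),$$
where $h_4=[\gamma]$ and $h_{10}=[\delta]$.

Define the grading $\varphi=6\cdot\mathrm{order}-2t+3s$. It is nonnegative on $M$, on $a_2$ and on $H^*(K,k)$. Filtering $\operatorname{Sym}M$ by trivial modules shows that
$$E\text{ vanishes where }\varphi<0\text{ or }t<6s-2.\tag{3}$$
The same holds for $H(\widetilde R/(\sigma,v))$. Hence $H$ and $H(R/3)$ vanish for $t<6s-2$.

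### Localizing at $b_1,b_2$

Let $C(P)$ be the double cobar complex for $\mathbb G_a\times\mathbb G_a$. The cocycles $b_1,b_2$ act on it as commuting chain maps. Let $\widehat H(P)$ be the cohomology of the fibre of
$$C(P)[b_1^{-1}]\oplus C(P)[b_2^{-1}]\to C(P)[(b_1b_2)^{-1}].$$
Let $\mathcal S(P)$ and $\mathcal Q(P)$ be the kernel and cokernel of the induced map on cohomology. There is an exact sequence
$$0\to\mathcal Q^{s-1}(P)\to\widehat H^s(P)\to\mathcal S^s(P)\to0.\tag{4}$$
When $P$ is a ring, this sequence is $H(P)$-linear and $\mathcal S(P)$ is a ring.

**Lemma 2.** For $P=\widetilde R/\sigma$, $\widetilde R$ or $R$, the map $H^s(P)\to\widehat H^s(P)$ is bijective for $s\ge1$ and surjective for $s=0$.

*Proof.* The derived quotient of $C(P)$ by $b_1,b_2$ has cohomology only in degrees $\le2$. For $\widetilde R/\sigma$, filter by trivial $K$-modules, for which this cohomology is $\Lambda(h_4,h_{10})$. The case of $\widetilde R$ follows by Nakayama, and that of $R$ by inverting $\sigma$.

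The derived quotient by $b_1^n,b_2^n$ therefore lies in degrees $\le4n-2$. The fibre of the comparison map is the colimit of these quotients shifted down by $4n-2$. So it lies in degrees $\le0$. ∎

### The special fibre

We have $M\subset\mathcal O(K)$, with quotient spanned by $X^2Y^2$. Let $h_{28}\in E^{1,28}$ be the extension class, which has order 9. Put $c=a_{18}^3$ and $c'=a_{24}^3$. Let $\ell$ be a variable of degree $-4$, weight 0 and order 3, and define
$$J=k[a_2,\ell,b_1,b_2,c,c']\otimes\Lambda(h_4,h_{10},h_{28}).$$
The value of $\varphi$ is 0 on $b_1,b_2,c,c'$. It is 1 on each $h_i$, 6 on $\ell$, and 8 on $a_2$.

**Lemma 3.** There are compatible isomorphisms $E[b_i^{-1}]=J[b_i^{-1}]$, under which $a_8^3=\ell b_1^2$ and $a_{20}^3=\pm\ell b_2^2$. Consequently:

* $\mathcal S(\widetilde R/\sigma)=J$;
* $E^s=J^s$ for $s\ge1$, and $E^0\to J^0$ is onto;
* $\mathcal Q^{-1}(\widetilde R/\sigma)$ is the image of $v\,k[a_2,c,c']$ in $\widehat H^0(\widetilde R/\sigma)$.

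*Proof.* Let $K_1$ be the first factor of $K$, with generator $\partial=\partial_X$. The semicolons above split $M$ over $K_1$ into Jordan blocks $V,V',V''$ of sizes $3,3,2$.

Take a block with basis $e_0,e_1,e_2$, where $\partial e_i=ie_{i-1}$. The degree $n$ part of $k[e_0,e_1,e_2]/(e_2^3)$ has dimension $3n$ for $n\ge1$. Apply $\partial^2$ to $e_2e_0^{n-1}$ and to the elements $e_2^2e_0^ie_1^{n-2-i}$. The $n$ results are independent modulo $e_2$. Hence this part is a free $K_1$-module. Likewise $\operatorname{Sym}(V'')/(a_{24}^3)$ is free in degrees $\ge2$.

Inverting $b_1$ kills the cohomology of free modules. The class $h_{28}$ restricts to the class of an extension $V''\to(\text{free})\to k$. Therefore
$$H^*(K_1,\operatorname{Sym}M)[b_1^{-1}]=k[a_8^3,c,c',b_1^{\pm1}]\otimes\Lambda(h_4,h_{28}).$$

All these generators come from $K$. So the localized Hochschild–Serre spectral sequence for $K_1\subset K$ collapses, adjoining $k[b_2]\otimes\Lambda(h_{10})$. It converges: in degree $s+2n$ and weight $t+12n$, the filtration $p$ satisfies $9p\le t-6s+7$, independently of $n$. This proves the claim for $b_1$. Exchanging $X$ and $Y$ gives the corresponding description for $b_2$.

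The only monomial of $E[b_1^{-1}]$ with the same degree, weight, order and polynomial degree in $M$ as $a_{20}^3$ is $a_8^3b_2^2/b_1^2$. Since $a_{20}^3\ne0$ in $E[(b_1b_2)^{-1}]$, the two agree up to sign.

The first two consequences now follow from Lemma 2 and (4). For the third, $\mathcal Q^{-1}$ is generated over $k[a_2,c,c']$ by $h_4h_{10}h_{28}/(b_1b_2)$. This class has weight 0 and order 1. It comes from $E^0$ by Lemma 2, so it is $\pm v$. ∎

## 4. Lifting classes

Let $Z\subset J$ be the image of $\mathcal S(\widetilde R)$. It is a subring containing $a_2,b_1,b_2$. By Lemma 2, $Z^s$ is the image of $\widetilde H^s$ for $s\ge0$. Thus $Z^s=\widetilde H^s/\sigma$ for $s\ge1$.

In $C(\widetilde R)$ we have $da_{12}=\gamma^3+\sigma g$ for some cochain $g$. Applying $d$ and cancelling $\sigma$ shows that $vb_1=0$ in $\widetilde H$. Similarly $vb_2=0$.

**Lemma 4.** There are $\Delta,\Delta'\in\widetilde H^0$ lifting $\ell b_1^2,\ell b_2^2$ with $b_2^2\Delta=b_1^2\Delta'$. Hence $\ell$ lifts to an element $L\in\mathcal S^{-4}(\widetilde R)$ of weight 0.

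*Proof.* We detect the obstruction on an invariant subscheme mod 3. Put
$$a=a_2,\qquad Q=x^2+ay,\qquad Q'=x^3+a^3Q+a^6x,$$
$$F_*=(Q^3-Q'^2)/a^3=y^3+x^5+ax^3y+a^4x^2y-a^5y^2+a^6x^3+a^7xy-a^9x^2.$$
Let $e=\gamma^3+a\delta+a^4\gamma$. The group adds $a\gamma,a\delta,a^3e$ to $x,Q,Q'$ respectively. So it adds $eQ'+\delta^3-a^3e^2$ to $F_*$. The family
$$F_*+p_{12}Q'+p_{18}Q+p_{24}x+p_{30}$$
is therefore $N$-stable, and $a,p_{18},p_{24}$ are invariant.

Give $p_i$ the order of $a_i$, and let $\widetilde R'$ be the Rees ring of this family. There is an equivariant map $\widetilde R\to\widetilde R'$ killing $v$. Modulo $\sigma$ it sends $a_i$ to $p_i$ for $i=12,18,24,30$, and kills $a_4,a_8,a_{10},a_{14},a_{20}$. All generators of $H(\widetilde R'/\sigma)$ visibly lift, so
$$H(\widetilde R')=k[\sigma,a,p_{18},p_{24},b_1,b_2]\otimes\Lambda(h_4,h_{10}).\tag{5}$$
Differentiating $X^2Y^2$ shows that, with a suitable choice of sign, $h_{28}\mapsto p_{24}h_4+p_{18}h_{10}$.

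Let $\mathcal D(P)$ be the fibre of $(b_2^2,-b_1^2):C(P)^{\oplus2}\to C(P)[4]$, taken in target weight 84. The map $J^{1,24}\oplus J^{1,60}\to J^{5,84}$ is injective, because $J^{-3,0}=0$. Hence
$$H^1\mathcal D(\widetilde R/\sigma)=\bigl(J/(b_1^2,b_2^2)\bigr)^{4,84}.$$
In degree 4, the ring $J/(b_1^2,b_2^2)$ has the $k[a_2,c,c']$-basis consisting of $b_1b_2$ and the products $b_ih_jh_m$. This basis remains independent in $H(\widetilde R'/\sigma)/(b_1^2,b_2^2)$, since $1,p_{18},p_{24}$ are independent over $k[a,p_{18}^3,p_{24}^3]$. Thus
$$H^1\mathcal D(\widetilde R/\sigma)\to H^1\mathcal D(\widetilde R'/\sigma)$$
is injective.

By (5), $H^1\mathcal D(\widetilde R')$ has no $\sigma$-torsion. So every $\sigma$-power torsion element of $H^1\mathcal D(\widetilde R)$ is divisible by $\sigma$, and Nakayama shows that there are none. Hence $H^0\mathcal D(\widetilde R)\to H^0\mathcal D(\widetilde R/\sigma)$ is onto. Apply this to a class above the pair $(a_8^3,\pm a_{20}^3)$. ∎

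The remaining classes come from topology. Let $(\ ,\ )$ be the invariant form on $\mathfrak t$, and let $\mathrm{Fr}$ be Frobenius on $\mathfrak t_k$. Define
$$\xi_n(\lambda)=(\lambda,\mathrm{Fr}^n\lambda)\in(S/3)^W=H^0(R/3),\qquad\eta_n=\beta\xi_n\in H^{1,3^n+1}.$$
If the cocycle $f$ represents $\eta_3$, put $\zeta=\beta[f^3]\in H^{2,84}$. Let $c_i\in S^W$ be the Chern classes of the adjoint representation.

**Lemma 5.** After possibly changing the sign of $h_{10}$, the classes $\eta_1,\eta_2,\eta_3,\eta_4,\zeta,c_{162},c_{216}$ have lifts to $\widetilde H$ whose images in $J$ are, up to sign,
$$h_4,\quad h_{10},\quad h_{28},\quad h_{82}:=ch_{28}+c'h_{10},\quad\nu:=b_1c'+b_2c,\quad c^3,\quad c'^3.$$
The first five lifts are killed by $v$.

*Proof.* **The lifts.** Multiplication by $\sigma$ lowers $\varphi$ by 6. By (3), every class of $H^{s,t}$ lifts to $\widetilde H$ with $0\le\varphi\le5$. The same holds for $R/3$ and $\widetilde R/v$.

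The two Chern classes thus lift with $\varphi=0$, the $\xi_n$ with $\varphi=4$, and $[f^3]$ with $\varphi=3$. Apply the connecting map for multiplication by $v$. This gives lifts of $\eta_n$ with $\varphi=1$ and of $\zeta$ with $\varphi=0$, all killed by $v$.

Let $\mathcal Y\subset\operatorname{Spec}R/3$ be defined by $a_2=a_4=a_8=a_{10}=a_{14}=a_{20}=0$. The action on $\mathcal Y$ is homogeneous for the order, and its cohomology is
$$k[a_{18},a_{24},b_1,b_2]\otimes\Lambda(h_4,h_{10}).$$
The class $h_{28}$ restricts to $a_{24}h_4+a_{18}h_{10}$. So the part of $J$ with $\varphi\le1$, namely $k[b_1,b_2,c,c']\{1,h_4,h_{10},h_{28}\}$, injects into this ring. It therefore suffices to restrict our classes to $\mathcal Y$.

**The classes $\eta_n$.** Functions on $\mathcal Y$ have weights divisible by 6, and $3^n+1\equiv4\pmod6$. So along $\mathcal Y$ we have
$$d\xi_n=u_n\,da_4+u_n'\,da_{10}\tag{6}$$
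for some functions $u_n,u_n'$. On the $\mathbb Z_{(3)}$-scheme with the same equations as $\mathcal Y$, the generators of $\operatorname{Lie}N$ act as $3\,\partial/\partial a_4$ and $3\,\partial/\partial a_{10}$. Hence
$$\eta_n|_{\mathcal Y}=u_nh_4+u_n'h_{10}.$$
The restriction of this class to $K$ is $N$-invariant, so $u_n,u_n'\in k[a_{18},a_{24}]$.

On $\mathfrak t_k$ we have $d\xi_n=(\,\cdot\,,\mathrm{Fr}^n\lambda)$. If $\lambda$ maps to $\mathcal Y$, then (6) shows that the vectors $\mathrm{Fr}^n\lambda$ span a space of dimension at most 2. Thus $\lambda$ lies in a plane defined over $\mathbb F_3$. The preimage of $\mathcal Y$ in $\mathfrak t_k$ has dimension 2, so it contains one of these finitely many planes, say $\mathfrak z$.

Let $d_6,d_8$ be the Dickson invariants of $\mathfrak z$. On $\mathfrak z$ they satisfy
$$\mathrm{Fr}^{n+2}\lambda=d_6^{3^n}\mathrm{Fr}^{n+1}\lambda-d_8^{3^n}\mathrm{Fr}^n\lambda.\tag{7}$$
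By weight, $u_1'=u_2=0$, and $u_1,u_2'$ are constants. These constants are nonzero, because $d\xi_1,d\xi_2$ are generically independent along $\mathfrak z$.

Again by weight, $u_3$ is a multiple of $a_{24}$ and $u_3'$ is a multiple of $a_{18}$. By (7) with $n=1$, both multiples are nonzero, and
$$a_{18}|_{\mathfrak z}=\pm d_6^3,\qquad a_{24}|_{\mathfrak z}=\pm d_8^3.$$
So $k[a_{18},a_{24}]$ injects into $\mathcal O(\mathfrak z)$. The image in $J$ of the lift of $\eta_3$ is nonzero, and by weight it is $\pm h_{28}$. Now (7) with $n=2$ gives $\eta_4=\pm c\eta_3\pm c'\eta_2$ on $\mathcal Y$, as required.

**The class $\zeta$.** Up to sign it is represented by $f^2|f+f|f^2$. This is a natural operation on $H^1$, and in characteristic 3 it is additive and Frobenius-semilinear. Hence $\zeta|_{\mathcal Y}=\pm(c'b_1+cb_2)$.

**The Chern classes.** The restriction of $\prod_\alpha(1+\alpha)$ to $\mathfrak z$ lies in $k[d_6^3,d_8^3]$. It is thus $GL_2(\mathbb F_3)$-invariant and a cube. So the eight nonzero linear forms on $\mathfrak z$ occur among the roots with a common multiplicity $m$, and $3\mid m$.

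Exactly $240-6m$ roots vanish at a nonzero $\mathbb F_3$-point of $\mathfrak z$. Elements of order 3 in $E_8$ have centralizer root systems $A_8$, $E_6A_2$, $D_7$ or $E_7$. These give $m=28,27,26,19$ respectively, so $m=27$. The total Chern class therefore restricts to $1-d_6^{27}+d_8^{27}$. ∎

## 5. The $E_2$-term

Put $B=k[a_2,\ell,b_1,b_2,c^3,c'^3]$. By Lemmas 4 and 5, $B\subset Z$. The ring $J$ is free of rank 72 over $B$.

**Lemma 6.** The $B$-module $Z$ has rank 36.

*Proof.* Let $\Sigma\subset\operatorname{Spec}R/3$ be the locus with nontrivial stabilizer scheme. Each of its points is fixed by a nonzero element $(\gamma,\delta)$ of $N$ or of $\operatorname{Lie}N$. We first show that $\dim\Sigma\le6$.

If $a_2=0$, a fixed polynomial has the form $y^3-(\gamma x+\delta)^2y+g(x)$, or $y^3+g(x)$ in the Lie algebra case. This gives at most $2+4$ parameters.

If $a_2\ne0$, the coefficient of $x^3$ shows that $\gamma\ne0$. The polynomials fixed by our element then form the ring generated by $x_1$ and $y_1$. Here $x_1=x^3-(a_2\gamma)^2x$, or $x_1=x^3$ in the Lie algebra case, and $y_1=y-g(x)$ with $\deg g=2$. Two fixed polynomials $F$ with the same $a_2$ differ by a polynomial of total degree at most 3 with no $y^3$ term. Comparing coefficients of $y^2,y,1$ puts this difference in the span of $1,x_1,y_1$. This gives at most $3+3$ parameters.

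Orbits have dimension 2. So some nonzero polynomial $g$ in the five invariants $a_2,\Delta,\Delta',c_{162},c_{216}$ vanishes on $\Sigma$. Where $g\ne0$, the mod 3 quotient stack is the quotient of an affine open subset of $\mathfrak t_k$ by a finite flat equivalence relation. It is therefore an affine scheme [SGA3, V.4.1]. Hence a power of $g$ kills $[\gamma^3]\in H^1(R/3)$, and so kills $b_1$.

Substitute $\Delta'=\Delta b_2^2/b_1^2$ and homogenize. We find that $\widetilde H[b_1^{-1}]$ is killed by a nonzero element of the polynomial ring $k[\sigma,a_2,\Delta,b_1,b_2,c_{162},c_{216}]$. Let $\mathcal M$ be its localization at the prime $(\sigma)$. A power of $\sigma$ kills $\mathcal M$, and there is an exact sequence
$$0\to\mathcal M/\sigma\to J\otimes_B\operatorname{Frac}B\to\ker(\sigma|\mathcal M)\to0.$$
So $\mathcal M$ has finite length, and the outer terms have equal length. Each has length 36, and the first is $Z\otimes_B\operatorname{Frac}B$. ∎

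Put $\mu=b_1cc'^2-b_2c^2c'$. Let $I\subset J$ be the $B$-span of the following 36 elements:
$$\{1,h_4\}\cdot\Bigl(\{1,\nu,\nu^2\}\{1,h_{10},h_{28},h_{82}\}\ \cup\ h_{10}h_{28}\{1,c,c',\nu c,\nu c',\mu\}\Bigr).\tag{8}$$

**Proposition 7.** The elements (8) form a $B$-basis of $I$, and $Z=I$.

*Proof.* Put $\theta=b_1h_{28}-b_2h_{10}$. Then
$$b_1h_{82}=\nu h_{10}+c\theta,\qquad b_2h_{82}=\nu h_{28}-c'\theta,$$
$$b_1\mu=\nu^2c-b_2^2c^3,\qquad b_2\mu=b_1^2c'^3-\nu^2c'.$$
After inverting $b_1$, the module $J$ has basis $\nu^ic^j\Lambda(h_4,h_{10},\theta)$ with $0\le i,j\le2$. The identities show that $I[b_1^{-1}]$ is the direct summand with basis
$$\{1,\nu,\nu^2\}\,\Lambda(h_4,h_{10})\,\{1,\theta,c\theta\}.\tag{9}$$
The same holds for $b_2$, with $h_{28},c'$ in place of $h_{10},c$. Hence $I$ is free of rank 36. Since $I=I[b_1^{-1}]\cap I[b_2^{-1}]$, the quotient $J/I$ is torsion-free.

Put $\omega=\mu h_{10}h_{28}$. We have $ch_{10}h_{28}=h_{10}h_{82}$ and $c'h_{10}h_{28}=h_{82}h_{28}$. So the subring of $Z$ generated by $B$ and the classes in Lemma 5 contains all of (8) except possibly $\omega$ and $h_4\omega$. It also contains $b_1\omega$ and $b_2\omega$. In particular:
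$$\text{this subring contains }I^s\text{ for every }s\ge6.\tag{10}$$
Since $J/I$ is torsion-free, Lemma 6 now gives $Z\subset I$.

It remains to lift $\omega$. Choose $y_i\in\widetilde H^6$ lifting $b_i\omega$. Then $b_2y_1-b_1y_2\in\sigma\widetilde H^8$. The basis (8) lies in degrees $\le6$, so $Z^8=b_1Z^6+b_2Z^6$. By Nakayama, $\widetilde H^8=b_1\widetilde H^6+b_2\widetilde H^6$. We may therefore change the $y_i$ by multiples of $\sigma$ so that $b_2y_1=b_1y_2$. Then $y_1/b_1=y_2/b_2$ is an element of $\mathcal S(\widetilde R)$ lifting $\omega$. ∎

**Proposition 8.**

1. For $s\ge4$, we have $H^s=\mathcal S^s(R)$. In particular, no nonzero element of $H^s$ is killed by powers of both $b_1$ and $b_2$.
2. For $s\ge1$, the group $H^s$ is killed by 3, and
$$\dim H^{s,t}=\dim I^{s,t}-\dim(J/I)^{s-1,t}.\tag{11}$$

*Proof.* The module $I$ is free over $k[b_1,b_2]$ on generators of degree at most 6. So $I^{s+4n}\subset(b_1^n,b_2^n)I$ for $s\ge3$. By Nakayama the same holds for $\widetilde H$. Thus $\mathcal Q^s(\widetilde R)=0$ for $s\ge3$. Lemma 2 and (4) give assertion 1 for $\widetilde R$, and inverting $\sigma$ gives it for $R$.

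We next show that $v$ kills $\widetilde H^s$ for $s\ge1$. For $s\ge4$ this follows from $vb_1=vb_2=0$. In particular, $v$ kills the lift of $\omega$.

In general, $I^s$ is spanned by elements $\ell^j\bar y$, where $y$ is a product of the chosen lifts and has degree $s+4j>0$. Such a product has a factor of positive degree, so $vy=0$. Choose $\widehat L_j\in\widehat H^{-4j}(\widetilde R)$ above $L^j$. Then
$$y\widehat L_j\in\widehat H^s(\widetilde R)=\widetilde H^s$$
lifts $\ell^j\bar y$ and is killed by $v$. These elements generate $\widetilde H^s$ by Nakayama.

Thus $\widetilde H^{s,t}$ is a finitely generated $k[\sigma]$-module for $s\ge1$. Its rank is $\dim H^{s,t}$, and also equals $\dim\operatorname{coker}\sigma-\dim\ker\sigma$. The cokernel is $I^{s,t}$. The kernel is the cokernel of $\widetilde H^{s-1,t}\to E^{s-1,t}$, which is $(J/I)^{s-1,t}$ for $s\ge2$.

For $s=1$ we must also check that the kernel of $E^0\to J^0$ lifts. The connecting map $E^0\to\widetilde H^1$ factors through $\widehat H^0(\widetilde R/\sigma)$. There this kernel maps into multiples of $v$, by Lemma 3. Since $v\widetilde H^1=0$, the connecting map vanishes on it. ∎

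## 6. Proofs of Theorems A and B

### Collapse

**Proposition 9.** The spectral sequence (1) collapses at $E_2$ with coefficients in $\mathbb Z_{(3)}$ and in $\mathbb F_3$.

*Proof.* All weights are even, so only $d_5,d_9,\dots$ can be nonzero. By (3), every class with $t<6s+30$ is a permanent cycle. This covers the quadratic invariant, $a_2,b_1,b_2,\eta_1,\eta_2,\eta_3$, and the mod 3 classes $[\gamma^3],[\delta^3]$. The Chern classes are also permanent cycles.

The $\xi_n$ are permanent cycles mod 3. Indeed, they are obtained from the quadratic invariant by the Milnor operations that act on $H^*(BT;k)$ as the derivations $t_i\mapsto t_i^{3^n}$.

The class $[f^3]$ defining $\zeta$ is also a permanent cycle. A class detected by $\eta_3$ comes from $H^{57}(|X_\bullet|,X_0;k)$. Its restriction to the 1-skeleton is the suspension of a representative of $\eta_3$ in $H^{56}(X_1;k)$, and $P^{28}$ cubes that representative.

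The Bockstein of a permanent cycle is a permanent cycle. To see this, lift a total mod 3 cocycle to an integral cochain whose leading component is a cocycle on $X_s$. This is possible because $H^*(X_s)$ is torsion-free. Dividing its coboundary by 3 gives a total cocycle detected by the algebraic Bockstein. Hence $\eta_4$ and $\zeta$ are permanent cycles.

Now take coefficients $\mathbb Z_{(3)}$, and assume inductively that $E_r=H$, where $r\ge5$. The derivation $d_r$ extends to $\mathcal S(R)$. The element $d_rL$ has degree $r-4\ge1$ and negative weight, so it is zero by Lemma 2. By (10) and Nakayama, $H^s$ for $s\ge6$ is spanned by monomials in $L$ and the permanent cycles above. So $d_r$ vanishes there. For any $y\in H$ it follows that $b_1^3d_ry=b_2^3d_ry=0$. Proposition 8(1) gives $d_ry=0$.

For coefficients $\mathbb F_3$, let $y\in H(R/3)$. The class $b_1y-[\gamma^3]\beta y$ has zero Bockstein, so it is the reduction of an integral class. Thus $b_1y$ is a permanent cycle, and similarly so is $b_2y$. Inductively, $d_ry$ is killed by $b_1$ and $b_2$. It has degree $s\ge5$, where $H^s(R/3)$ is an extension of $H^{s+1}$ by $H^s$. Proposition 8(1) again gives $d_ry=0$. ∎

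This proves Theorem B(1).

### Proof of Theorem A

The free part is given by Borel's theorem. By collapse, the torsion of $H^n(BG;\mathbb Z_{(3)})$ has length
$$\tau_n=\sum_{s\ge1,\ s+2t=n}\dim H^{s,t}.$$
Collapse mod 3 and Proposition 8 give $\dim H^n(BG;k)=r_n+\tau_n+\tau_{n+1}$. By the universal coefficient theorem, every cyclic torsion summand therefore has order 3.

It remains to sum (11). Write brackets for the series in total degree $s+2t$. Then
$$\tau=[I^{\ge1}]+q[I^{\ge0}]-q[J^{\ge0}].$$
Both $I$ and $J$ are free over $k[b_1,b_2]$. For $n\ge-3$, the polynomials of degree $n$ in $b_1,b_2$ have series
$$\frac{q^{26n}-q^{36}q^{62n}}{1-q^{36}}+\epsilon_n,$$
where $\epsilon_n=0$ for $n\ge-1$, $\epsilon_{-2}=q^{-88}$, and $\epsilon_{-3}=q^{-114}+q^{-150}$.

The terms $q^{26n}$ are summed by inverting $b_1$ and setting $b_2=0$. By (9), $I$ and $J/I$ then become free over $k[a_2,\ell b_1^2,c^3,c',b_1^{\pm1}]$. Their bases are
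$$\Lambda(h_4,h_{10})\{1,h_{28},ch_{28}\}\quad\text{and}\quad\Lambda(h_4,h_{10})\{c,c^2,c^2h_{28}\}.$$
Use powers of $b_1$ to move the first basis into degrees $s=1,2$ and the second into degrees $s=0,1$. The first series minus $q$ times the second is $n_1$.

The terms $q^{62n}$ give $n_2$ in the same way. The ring is $k[a_2,\ell b_2^2,c,c'^3,b_2^{\pm1}]$, and the bases are
$$\Lambda(h_4,h_{28})\{1,h_{10},c'h_{10}\}\quad\text{and}\quad\Lambda(h_4,h_{28})\{c',c'^2,c'^2h_{10}\}.$$

Only the elements of (8) in degrees $s=4,5,6$ contribute terms $\epsilon_n$. With $e=q^{21}+q^{57}+q^{165}$, their series are
$$g_4=q^{340}+(q^{179}+q^{335})e,\qquad g_5=q^{349}+(q^{340}+q^{344})e,\qquad g_6=q^{349}e.$$
Their contribution is the series of $k[a_2,c^3,c'^3]$ times
$$q^{-88}(g_5+g_6)+q^{-87}(g_4+g_5+g_6)+(q^{-113}+q^{-149})g_6=n_3.\qquad∎$$

### Proof of Theorem B(2)

Write $\mathcal H^n=H^n(BG;\mathbb Z_{(3)})$, with filtration $F^\bullet$ from (1). Choose $x_{26},x_{62}\in F^2$ detected by $b_1,b_2$. All weights are even, so $\mathcal H^{139}$ and $\mathcal H^{175}$ lie in $F^3$. We obtain a complex of $k$-vector spaces
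$$\mathcal H^{113}\xrightarrow{(x_{26},\,x_{62})}\mathcal H^{139}\oplus\mathcal H^{175}\xrightarrow{(x_{62},\,-x_{26})}F^5\mathcal H^{201}.$$

Let bars denote quotients by $(b_1,b_2)$. In degrees $s\ge5$, the module $\bar I$ has total degree at least 349. By Nakayama and collapse, the last map is therefore onto.

By (11), the Euler characteristic of the complex is
$$\sum_{s\ge5,\ s+2t=201}\left(\dim\bar I^{s,t}+\dim\bar I^{s-1,t}-\dim\bar J^{s-1,t}\right)=1.$$
The only contribution is $h_4h_{10}\nu\in\bar I^{4,98}$. So there is a nonzero $y\in\mathcal H^{113}$ with $x_{26}y=x_{62}y=0$. Its reduction mod 3 is nonzero by Theorem A.

Let $V$ be an elementary abelian 3-subgroup. If $V$ is conjugate into $T$, then $y|_V=0$ because $y$ has odd degree.

Suppose that $V$ is not conjugate into $T$. Let $\mathfrak p_V\subset H^*(BG;k)$ be the prime ideal of classes with nilpotent restriction to $V$. Quillen [Q] proved that $\mathfrak p_{V'}\subset\mathfrak p_V$ if and only if $V$ is conjugate into $V'$. Taking $V'$ to be the 3-torsion of $T$, we have $\mathfrak p_{V'}=F^1$. So $F^1\not\subset\mathfrak p_V$.

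For $s\ge7$ we have $H^s=b_1H^{s-2}+b_2H^{s-2}$, and the same follows mod 3 from the Bockstein sequence. By collapse,
$$(F^1)^7\subset F^7\subset(x_{26},x_{62}).$$
So one of $x_{26},x_{62}$ restricts non-nilpotently to $V$. The ring $H^*(BV;k)$ is a polynomial algebra tensored with an exterior algebra, and its non-nilpotent elements are not zero divisors. Hence $y|_V=0$. ∎
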